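\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newenvironment{Proof}[1][Proof]{\noindent{\bf #1:}}{\hfill$\rule{2mm}{2mm}$\par\medskip}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}\def\LL{\mathbb L}
\def\Tr{{\rm Tr}}\def\tr{{\rm tr}}\def\wt{{\rm wt}}
\def\cP{{\cal P}}\def\cE{{\cal E}}\def\cI{{\cal I}}\def\cB{{\cal B}}
\def\cR{{\cal R}}\def\cN{{\cal N}}
\def\bb{{\bf b}}\def\bd{{\bf d}}\def\bp{{\bf p}}
\def\w{\mathfrak w}\def\n{\mathfrak n}\def\gb{\mathsf b}
\def\ep{\epsilon}\def\ein{\epsilon_{\rm in}}
\def\la{\langle}\def\ra{\rangle}

\begin{document}
\title{\bf The L\"uscher term and the string spectrum of colour flux tubes on a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
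\maketitle

\begin{abstract}
We derive the free bosonic string from the Kogut--Susskind Hamiltonian of $SU(N)$ gauge theory in three space dimensions, for every $N\ge2$ and at a fixed, sufficiently strong coupling. We consider a closed tube of colour electric flux of length $L$, pointing in an off-axis direction of a coordinate plane, and determine each of its low-lying energy levels up to $o(1/L)$. The levels and their multiplicities are those of one massless boson on a circle. In particular, if $2\pi v/L$ is the spacing of the oscillator levels, then the ground state energy is $\sigma L-\pi v/(6L)+o(1/L)$, with the universal coefficient predicted by L\"uscher. The proof turns the flux tube into a two-dimensional system of interacting fermions, and shows that its renormalization group trajectory is asymptotic to that of an XXZ chain.
\end{abstract}

\tableofcontents

\section{Introduction}

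Grundling and Rudolph \cite{GR} constructed the field algebra and the observables of Hamiltonian QCD on an infinite lattice. Among the problems they left open were the analysis of colour charge and that of the dynamics. The existence of the dynamics and of ground states was settled in \cite{GR2}, and on a finite lattice the global colour charge is known to be a $\Z_3$-valued electric flux \cite{KR}. Here we ask what the Hamiltonian does in a sector which carries such a flux.

The expected answer is that the flux forms a tube which vibrates like a string. For a closed tube of length $L$ and transverse momentum $P$, the predicted levels are
\begin{equation}\label{pred}
\sigma L+\frac{P^2}{2\mathsf mL}+\frac{2\pi v}{L}\Big(\cN-\frac c{12}\Big)+o(1/L),\qquad\cN=0,1,2,\ldots,
\end{equation}
where $c$ is the number of directions in which the tube moves freely. The tension $\sigma$, the mass density $\mathsf m$ and the velocity $v$ depend on the model. The zero point term, due to L\"uscher, Symanzik and Weisz \cite{LSW,Lu}, is universal. There is strong numerical evidence for this picture, see e.g.\ \cite{ABT}.

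The leading term has long been understood at strong coupling, through the area law \cite{OS}. The others come from massless modes, which a strong coupling expansion does not control. Kogut, Sinclair, Pearson, Richardson and Shigemitsu \cite{KSPRS} observed that an off-axis string is a free fermion chain to first order in that expansion, and they computed power law corrections from this. On the rigorous side, the closest results known to us concern classical spin and dimer models. Gaussian free field fluctuations were proved for weakly interacting dimers in \cite{GMT}, and recently by Laslier and Lubetzky \cite{LL} for tilted interfaces of the three-dimensional Ising model, which is dual to $\Z_2$ gauge theory. A universal finite size term was obtained for perturbed planar Ising models in \cite{GM}.

We prove (\ref{pred}), with multiplicities, for $SU(N)$ at a fixed strong coupling. The tube points in an off-axis direction of a coordinate plane. It moves freely only within that plane, so $c=1$. In two space dimensions, where the same proof applies, this is the whole prediction.

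There are two parts to the proof. First we represent the flux sector by a Grassmann integral on the world sheet. This combines a space-time polymer expansion in the style of \cite{KT}, Dobrushin's walls \cite{Do} and the Kac--Ward sign rule \cite{KW}. The resulting interaction is weak, but retarded and not integrable. Then we compare it with the XXZ chain by a fermionic renormalization group (cf.~\cite{GeMa,GMR}). That such a comparison should hold is Haldane's Luttinger liquid picture \cite{Ha}, and the idea of controlling a marginal coupling by an exact solution goes back to \cite{BGPS}. We read the running couplings off the finite size energies of the XXZ chain, so that no Ward identities or beta function identities are needed.

We do not include dynamical quarks, which would allow the tube to break. Nor do we treat open strings or the continuum limit.

Sect.~\ref{model} defines the flux sectors and states the theorem. Sect.~\ref{red} derives the Grassmann representation, and Sect.~\ref{RG} constructs the renormalization map. In Sect.~\ref{XXZ} we control the trajectories of the XXZ chain, and in Sect.~\ref{solve} we compare the two systems and finish the proof. An appendix contains the estimate on Gaussian integrals which we use.

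\section{The flux sectors}\label{model}

\subsection{The lattice model.}

Let $G=SU(N)$, $N\ge2$. Our notation is as follows.
\begin{itemize}
\item On $\Z^3$ we use the longitudinal coordinate $s=x_1+x_2$ and the transverse coordinates $h=(x_2,x_3)$. Links are oriented along ${\bf e}_1,{\bf e}_2,{\bf e}_3$. A \emph{layer} is the set of sites with a given $s$, and a \emph{cut} is the set of links joining two consecutive layers.
\item For $\bb\in\Z_K^2$, the finite lattice $\Lambda_\bb$ is obtained by reducing $h$ modulo $K$ and identifying $(s,h)$ with $(s+L,h+\bb)$. We are interested in $\bb=(n,0)$, where this period is the vector $(L-n,n,0)$.
\item The physical Hilbert space consists of the gauge invariant functions in $\bigotimes_\ell L^2(G)$, with one factor for each link $\ell$.
\item The electric energy $\cE$ is the sum of the Casimir operators of the links. The least nonzero value of a Casimir is $c_F=(N^2-1)/2N$. It is attained only in the fundamental representation and its conjugate.
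\item For a plaquette $\square$ with holonomy $U_\square$ we put $W_\square=\tr\,U_\square+\tr\,U_\square^*$.
\end{itemize}
The Kogut--Susskind Hamiltonian \cite{KS} is
\[
H=\frac{g^2}2\,\cE-\frac1{g^2}\sum_\square W_\square ,
\]
and $E_{\rm vac}$ is its lowest eigenvalue. The \emph{flux} through a cut is the sum in $\Z_N$ of the $N$-alities of the representations on its links. It commutes with $H$, and by the Gauss law it is the same for all cuts. The transverse translations $T_\bd$, $\bd\in\Z_K^2$, also commute with $H$.

\begin{Definition}
For $\bp\in(2\pi/K)\Z^2$ let $E_0\le E_1\le\cdots$ be the eigenvalues of $H-E_{\rm vac}$ on $\Lambda_{(n,0)}$, with multiplicity, in the sector where the flux is $1$ and $T_\bd=e^{i\bp\cdot\bd}$.
\end{Definition}

\subsection{The string spectrum.}

Given $v,\mathsf m>0$ and $p\in\R$, let $\varpi_0(p)\le\varpi_1(p)\le\cdots$ be the list of the numbers
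\[
\frac{(p+2\pi k)^2}{2\mathsf m}+2\pi v\Big(\cN-\frac1{12}\Big),\qquad k\in\Z,\quad\cN=0,1,2,\ldots,
\]
in which each pair $(k,\cN)$ occurs $d_\cN$ times, where $\sum d_\cN x^\cN=\prod_{j\ge1}(1-x^j)^{-2}$. These are the levels of a free closed string of unit length whose momentum is $p$ modulo $2\pi$.

\begin{Theorem}\label{main}
Let $N\ge2$ and $0<\rho_0\le\frac12$. There is a $g_0$ such that for every $g\ge g_0$ and every rational $\rho\in[\rho_0,1-\rho_0]$ there are $\sigma,v,\mathsf m>0$ with the following property. For each $i\ge0$,
\[
E_i=\sigma L+\frac{\varpi_i(p_1)}L+o(1/L)\qquad\hbox{as }L\to\infty\hbox{ with }n=\rho L\in\Z,
\]
uniformly in even $K\in[L^3,e^{\sqrt L}]$ and in $\bp$ with $|p_1|\le7\pi/8$. In particular, for $\bp=0$,
\[
E_0=\sigma L-\frac{\pi v}{6L}+o(1/L).
\]
\end{Theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item The coupling stays fixed as $L\to\infty$. The proof gives $\sigma=g^2c_F/2+O(g^{-2})$, while $v$ and $1/\mathsf m$ are of order $g^{-2}$.
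\item The velocity is determined by the excited levels, so the last formula has no free parameter in its $1/L$ term.
\item To this order the energy is exactly quadratic in $p_1$, as if the lattice were continuous in that direction, and it does not depend on $p_2$. Deleting $x_3$ throughout gives the theorem in two space dimensions.
\end{enumerate}

Below, all constants are uniform in $\rho\in[\rho_0,1-\rho_0]$. They may depend on $N$, $\rho_0$ and on parameters which have already been fixed, unless we say otherwise.

\section{The flux tube as a fermion system}\label{red}

\subsection{Fermion actions.}

Let $t>0$ be small, and put $\kappa=1/N$ for $N\ge3$, $\kappa=1$ for $N=2$, and $k_F=\pi\rho$. We use two lattices $\LL_q=\Z\times q^{-1}\Z$, $q=1,2$, with points $x=(x_0,x_1)$. The first serves for the flux tube and the second for the XXZ chain. Define
\[
D_q(k)=1-e^{-ik_0-\varepsilon_q(k_1)},\qquad\varepsilon_q(k_1)=2t_q\big(\cos(k_F/q)-\cos(k_1/q)\big),
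\]
where $t_1=\kappa t$ and $t_2=4t_1\cos(k_F/2)$. Both $\varepsilon_q$ vanish at $\pm k_F$, with the same slopes $\pm v_0$, $v_0=2t_1\sin k_F$.

On a torus of sides $M\ge L$ we take Grassmann variables with
\begin{equation}\label{bc}
\psi^\pm_{x+(M,0)}=-e^{\pm i\vartheta_1}\psi_x^\pm,\qquad\psi^\pm_{x+(0,L)}=(-1)^{n+1}e^{\mp ip_1}\psi_x^\pm,
\end{equation}
and write
\[
Z_q(\hat U)=\int d\psi\,\exp\big(-\la\psi^+,D_q\psi^-\ra+\hat U(\psi)\big).
\]
Here $n$ need not equal $\rho L$. We put
\[
\xi=n-\rho L,\qquad\alpha_\pm=\frac\xi2\pm\frac{p_1}{2\pi},\qquad A_1=\alpha_+^2+\alpha_-^2-\frac16,\qquad A_2=\alpha_+\alpha_- ,
\]
and call the torus \emph{admissible} if $|\alpha_\pm|\le7/16$. The allowed momenta satisfy $\pm k_1-k_F\in\frac{2\pi}L(\Z+\frac12+\alpha_\pm)$, so they then stay at distance at least $\pi/8L$ from $\pm k_F$.

An \emph{interaction} is a sum $U=\sum_r\int U_r(\mathsf x_1,\ldots,\mathsf x_r)\psi_{\mathsf x_1}\cdots\psi_{\mathsf x_r}$ with antisymmetric kernels and equally many $\psi^+$ and $\psi^-$ in each term. Here $\mathsf x$ comprises a position and the labels of a field, and on a lattice the integral is a sum. In infinite volume let
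\[
\|U\|_\lambda=\sum_r\lambda^r\sup_{\mathsf x_1}\int|U_r|\,\big(1+{\rm diam}\{x_1,\ldots,x_r\}\big)^3\,d\mathsf x_2\cdots d\mathsf x_r .
\]
A constant term contributes its absolute value per unit area. On a torus, $|\cdot|_\lambda$ is the same norm without the diameter factor. The periodization $\cP U$ is obtained by evaluating $U$ on fields obeying (\ref{bc}), with the first point restricted to one period. Clearly $|\cP U|_\lambda\le\|U\|_\lambda$. Put $\lambda_*=\log(1/t)$.

\begin{Definition}
A \emph{model} on $\LL_q$ is an interaction $U$, invariant under translations and under $x_1\to-x_1$, together with interactions $\hat U$ on the tori under consideration. It is \emph{$\eta$-small} if $\|U\|_{\lambda_*}\le\eta$ and $|\hat U-\cP U|_{\lambda_*}\le\eta L^{-3}$.
\end{Definition}

We take $tg^2$ as the time step, so that $tg^2H=\tau\cE-t\sum W_\square$ with $\tau=tg^4/2$. Let $\mu_0=-2t_1\cos k_F$.

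\begin{Proposition}\label{grass}
Let $t$ be small enough and $\tau\ge1/t$. For $|\mu|\le1$ there is a model $U(g,\mu)$ on $\LL_1$, with real kernels, such that:
\begin{itemize}
\item[(i)] In the norm $\|\cdot\|_{\lambda_*}$, $U(g,\mu)$ is continuous in $\mu$, and as $g\to\infty$ it converges uniformly to $(e^{\mu-\mu_0}-1)\la\psi^+,(1-D_1)\psi^-\ra$.
\item[(ii)] Let $L$ be large, $L\le M\le4L$, and let $n,K,\bp$ be as in Theorem~\ref{main}. Then $|\hat U-\cP U|_{\lambda_*}\le e^{-cL}$ and
\[
e^{M(\mu n+\tau c_FL)}\sum_ie^{-Mtg^2E_i}=\frac1{K^2}\sum_{\vartheta\in(2\pi/K)\Z_K^2}e^{-in\vartheta_1}Z_1(\hat U)+O(e^{-2LM}).
\]
Here $\hat U$ may depend on $K$, $\bp$ and $\vartheta$.
\end{itemize}
\end{Proposition}

The proof occupies the rest of this section. The letter $\delta$ denotes a quantity bounded by $t^c$, where $c>0$ may change from line to line.

We use the cluster expansion in the following form \cite{KP}. Suppose that the connected subsets $S$ of a graph of bounded degree have weights bounded by $\delta^{|S|}$, and that sets which meet or are adjacent exclude each other. Then the logarithm of the partition function in any region is $\sum_C\Phi(C)$, over the connected subsets $C$ of the region. The term $\Phi(C)$ depends only on the weights of subsets of $C$, and $|\Phi(C)|\le\delta^{|C|}$. The series converges absolutely in the weights, so these may lie in a commutative Banach algebra.

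\subsection{Removing the vacuum.}

Expand $e^{-tg^2H}$ in a Dyson series, and let $Q_B$ be the sum of the terms in which the set of plaquettes used is exactly $B$. The \emph{type} of a link records its $N$-ality, and whether its representation is trivial, fundamental or neither. A link is \emph{excited} if its representation is not trivial. Inserting the projections onto types at integer times, we write $\Tr(T_\bd^{-1}e^{-Mtg^2H})$ as a sum over \emph{histories}. A history assigns types to the links at each time $m$, and a set $B_m$ to each slab $[m,m+1]$. It lives on a four-dimensional lattice $X_{\bd,\bb}$. This is the flat $\Z_K^2$-bundle over $\T=\Z_M\times\Z_L$ with holonomies $\bd$ and $\bb$.

The \emph{support} of a history consists of the points $(m,x)$ such that $x$ lies on a plaquette of $B_m$, or on a link which is excited at time $m$ or $m+1$. The weight of a history is the product of the weights of the connected components of its support. Each component carries a flux, which is the same for all cuts and all times.

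Call an excited link \emph{frozen} in a slab if it lies on no plaquette of $B_m$. By H\"older's inequality and $\|W_\square\|\le2N$, the operator of one component in one slab has trace norm at most
\begin{equation}\label{holder}
(e^{2Nt}-1)^{|B_m|}\,\Tr\,e^{-\tau\cE}.
\end{equation}
This trace is over the states of the links involved, with the types of the frozen links fixed. It is at most $C^{\#{\rm links}}e^{-(\tau-1)\min\cE}$, and each frozen link contributes at least $c_F$ to $\min\cE$. Hence the components with support $S$ have total weight at most $\delta^{|S|}$.

In the sector of flux $1$, let the \emph{sheet} $I$ be the union of the components with nonzero flux. The sum over all the other components is $\exp\sum_C\Phi(C)$, where $C$ runs over the connected sets which do not touch $I$. The same expansion of the full trace, with $M\to\infty$, expresses $-tg^2E_{\rm vac}$ as the sum per unit time of the cluster terms on $\Z\times\Lambda_\bb$. Projecting these to $X_{\bd,\bb}$ gives $-Mtg^2E_{\rm vac}=\sum_C\tilde\Phi(C)$. Here $|\tilde\Phi(C)|\le\delta^{|C|}$, and $\tilde\Phi(C)=\Phi(C)$ unless $C$ meets all $M$ slabs. Therefore
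\begin{equation}\label{sheets}
\Tr_{{\rm flux}\,1}\big(T_\bd^{-1}e^{-Mtg^2(H-E_{\rm vac})}\big)=\sum_I\wt(I)\prod_C\big(1+\varphi_I(C)\big),
\end{equation}
where $|\varphi_I(C)|\le\delta^{|C|}$. This factor depends on $I$ only through whether $C$ touches $I$, and it vanishes unless $C$ touches $I$ or meets all slabs. Expanding the product, we obtain a sum over \emph{decorated sheets}, i.e.\ sheets with a family of such sets $C$, called decorations.

\subsection{Walls.}

A face $[m,m+1]\times[s,s+1]$ of $\T$ is \emph{regular} for a decorated sheet if:
\begin{itemize}
\item no plaquette of $B_m$ and no decoration meets the layers $s$, $s+1$ in the slab $m$;
\item exactly one link within or between these layers is excited, and it is a fundamental link of the cut.
\end{itemize}
The \emph{occupation number} of a regular face is $1$ if that link has direction ${\bf e}_2$, and $0$ if it has direction ${\bf e}_1$. Take all faces within distance $3$ of an irregular face, and split this set into edge-connected components $Y$. The part of the bundle and of the decorated sheet over $Y$, up to isomorphism, is a \emph{wall} $\w$ with base $Y$. Its size $|\w|$ is the number of points of its support plus the sizes of its decorations.

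Suppose $Y\ne\T$. Outside the walls and along their boundaries the string marks one point of each fibre. So there is exactly one way to glue walls and regular faces together, whenever the bases share no edge and the occupation numbers match. We conclude that such compatible collections correspond bijectively to decorated sheets modulo transverse translations, on all the bundles $X_{\bd,\bb}$ taken together. In this statement we admit as a wall any local data of the above kind with connected support, on the restriction to $Y$ of one of these bundles.

To see that the support of a wall is connected, note that a component of $I$ passes over every face. As there is a regular face, $I$ is connected. Every component of its part over $Y$ therefore reaches the string over the boundary of $Y$. It then has flux $1$ over all of $Y$, so it contains the string over every regular face of $Y$, and is unique.

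\begin{Lemma}\label{walls}
After multiplication by $e^{M\tau c_FL}$, the weight of a decorated sheet is a product of weights $\wt(\w)$ of its walls. For each fixed $A$, small $t$ and large $L$,
\[
\sum_{\w\ {\rm with\ base}\ Y}|\wt(\w)|\,e^{A|\w|}\le\delta^{|Y|}.
\]
\end{Lemma}
\begin{Proof}
By the Peter--Weyl theorem, the physical states with given link representations form the tensor product over the sites of the spaces of intertwiners. A plaquette operator acts only on the factors at its corners. At a site with no excited link, or with just one incoming and one outgoing fundamental link, the factor is canonically $\mathbb C$. A regular face contributes $e^{-\tau c_F}$. This gives the factorization.

For a row of $k$ faces in $Y$ we use (\ref{holder}) with $\cE-kc_F$ in place of $\cE$. Each cut has flux $1$, hence energy at least $c_F$. Thus $\min(\cE-kc_F)\ge0$, and each frozen link adds at least $c>0$ to this lower bound, with at most one exception per cut. An irregular face which meets no plaquette or decoration has a link which does add to it. So the number of plaquettes, of such links and of points of decorations is at least $c|\w|$, and $|\wt(\w)|\le\delta^{|\w|}$.

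In a given bundle there are at most $C^j$ labelled connected supports of size $j$ through a given point. The decorations touching such a support sum to at most $e^j$, and those meeting all slabs to at most $\exp(K^2L\delta^M)\le2$. If $Y$ has diameter at least $L/2$, there are at most $K^4$ bundles, and otherwise there is one. If $Y=\T$, each component of $I$ has at most $K^2$ positions. As $K\le e^{\sqrt L}$, these factors are absorbed.
\end{Proof}

\subsection{The Grassmann integral.}

Multiply the terms on $X_{\bd,\bb}$ by $e^{i\bp\cdot\bd+i\vartheta\cdot\bb}$. The sum over $\bd$, taken modulo translations, projects onto the momentum $\bp$. The average over $\vartheta$ in Proposition~\ref{grass} selects $\bb=(n,0)$. By Lemma~\ref{walls}, the terms with $Y=\T$ belong to the error, and we drop them.

\smallskip\noindent\emph{Curves.} In each wall choose a point of the fibre over every interior vertex, by a rule depending only on the wall. Together with the string this gives a section $h$. The increments of its second component vanish outside the walls and on their boundaries. So $e^{ip_2d_2+i\vartheta_2b_2}$ is a product of phases attached to the walls, which are $1$ for bases of diameter less than $L/2$.

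The increments of the first component form a conserved $\Z_K$-valued flow on the dual graph. Outside the walls it runs upwards through the occupied faces. The numbers of lines entering and leaving a wall agree modulo $K$, hence exactly, as $K>4L^2$. Using a spanning tree, lift the flow inside the wall to a conserved integer flow. Draw it as smooth oriented arcs and loops in $Y$, in general position and vertical at the boundary. If the wall is a single path of steps ${\bf e}_1,{\bf e}_2$ at all integer times, we take the non-crossing upward world lines of the steps ${\bf e}_2$.

Altogether we get closed curves on $\T$. Their total winding numbers satisfy $w_0\equiv b_1$ and $w_1\equiv-d_1$ modulo $K$. Let $\rm cr$ be the number of crossings and $\rm rot$ the total turning angle divided by $2\pi$. Then
\begin{equation}\label{KWs}
(-1)^{\#{\rm curves}+{\rm cr}+{\rm rot}}=(-1)^{w_0+w_1+w_0w_1}.
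\end{equation}
Indeed, resolving a crossing according to the orientations changes neither side. Among disjoint simple curves, the contractible ones have ${\rm rot}=\pm1$. The others have ${\rm rot}=0$ and, up to sign, the same primitive homology class. Their number is thus odd exactly when $w_0$ or $w_1$ is odd.

\smallskip\noindent\emph{Monomials.} Place $\psi^\pm$ on the spatial edges of $\T$, with Gaussian weight $e^{-\psi^+\psi^-}$. To a face outside the walls assign $1+e^\mu\psi^+_{\rm top}\psi^-_{\rm bottom}$. To a wall assign
\begin{equation}\label{monom}
\wt(\w)\,e^{\mu n(\w)}\,(-1)^{\#{\rm loops}+{\rm cr}+{\rm rot}}\prod_{\rm arcs}\psi^+_{\rm end}\psi^-_{\rm start},
\end{equation}
times its phase, and times the factor which (\ref{bc}) prescribes for $\psi^+$ whenever one of its curves passes to the next period.

The integer $n(\w)$ is a sum over the maximal rows of $Y$. A row which closes up contributes $n$. Any other row contributes the increment of the first component of $h$ between its ends, represented by the integer of least absolute value. The ends are joined by excited links over the row, by the Gauss law, so $|n(\w)|\le C|\w|$.

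The Grassmann integral enforces the matching of occupation numbers, and gives $-1$ for each closed curve which is not a loop of a single wall. By (\ref{KWs}) the signs and phases combine to
\[
(-1)^{w_1(w_0+n)}\,e^{i\bp\cdot\bd+i\vartheta\cdot\bb}.
\]
For $\bb=(n,0)$ the sign is $+1$, because $K$ is even. Also, the exponent of $e^\mu$ in each slab is then congruent to $n$ modulo $K$. It equals $n$ unless the walls have total size at least $cK$. By Lemma~\ref{walls}, the terms where they do contribute at most $e^{CLM-cK}$, both to (\ref{sheets}) and to the Grassmann integral. So the integral reproduces the left side of (ii), with the stated error.

Let $\zeta(Y)$ be the sum of the terms (\ref{monom}) with base $Y$. Walls of size less than $L/10$ do not depend on the volume, and we make the same choices for them as on the plane. On the plane their weights are real, since $f(U)\mapsto\overline{f(\bar U)}$ is an antiunitary symmetry which fixes Wilson lines. The map $x\to-x$, $U\to U^T$ is a symmetry which reverses the order of the steps of a string. Averaging our choices over this reflection makes $\zeta$ reflection covariant.

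\smallskip\noindent\emph{The limit $g\to\infty$.} For $x>0$, the operator $e^{-x\tau(\cE-kc_F)}$ of a row tends in norm to the projection onto single fundamental paths of steps ${\bf e}_1,{\bf e}_2$. In the vacuum the corresponding limit is the projection onto the constant function, so all decorations vanish. Between paths, $W_\square$ can only exchange two consecutive steps ${\bf e}_1,{\bf e}_2$, as one sees from the $N$-alities. Since $\int\tr(BA^{-1})\,\tr(AX)\,dA=\tr(BX)/N$, the matrix element is $\kappa$. For $N=2$ both terms of $W_\square$ contribute. By dominated convergence, the limiting wall weights are those of the Dyson expansion of the free fermion transfer operator
\[
\exp\sum_s\big(\mu\,c_s^*c_s+t_1(c^*_{s+1}c_s+c_s^*c_{s+1})\big).
\]

Expand this operator in the same way in each slab, take the coherent state kernels of the terms, and group them into bases $Y$. This gives polynomials $\zeta^0(Y)$ which obey the same bounds as $\zeta(Y)$. For them the total integrand is the product of the kernels of the slabs, which is exactly Gaussian. Unlike $\zeta(Y)$, they involve the variables on the interior edges of $Y$. Integrating these out gives $\lim_g\zeta(Y)$, up to monomials which violate particle conservation in a hole of $Y$ and hence never contribute. The interior variables occur in no other factor. We may therefore replace $\zeta(Y)$ by
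\[
\zeta(Y)-\lim_{g\to\infty}\zeta(Y)+\zeta^0(Y)
\]
for bases of diameter less than $L/2$, without changing the integral. On the plane we do this for all bases.

\smallskip\noindent\emph{Exponentiation.} Divide $\zeta(Y)$ by the product of $1+e^\mu\psi^+_{\rm top}\psi^-_{\rm bottom}$ over the faces of $Y$. The integrand becomes a Gaussian times a polymer partition function. Its weights lie in the even Grassmann algebra. Give this algebra the $\ell^1$ norm with weight $\lambda_*$ per field. The weights are then bounded by $(C\lambda_*^Ct^c)^{|Y|}=\delta^{|Y|}$, so the cluster expansion converges. It defines $\hat U$ on the torus and $U$ on the plane. The difference $\hat U-\cP U$ involves only clusters of total size at least $L/10$, and is $O(e^{-cL})$. Part (i) follows by dominated convergence. This proves Proposition~\ref{grass}.\hfill$\rule{2mm}{2mm}$

\section{The renormalization map}\label{RG}

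\subsection{One step.}

Let $\chi:\R^2\to[0,1]$ be smooth and radial, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. We use fields $\psi^\pm_\omega(x)$, $x\in\R^2$, $\omega=\pm$, with the covariance $\Gamma$ whose Fourier transform is $\chi/d_\omega$, where $d_\omega(k)=ik_0+\omega v_0k_1$. To \emph{smooth} an interaction means to apply the multiplier $\chi(k/2)$ to each field. This does not change its integral with respect to $d\mu_\Gamma$.

Put $a_j=a_0\gamma^{-j}$ and $L_j=a_jL$, with $\gamma$ large and $a_0$ small. The torus at scale $j$ has sides $a_jM$ and $L_j$. Its boundary conditions are those for which $e^{\mp i\omega k_Fx_1}\psi_\omega^\pm(a_jx)$ obeys (\ref{bc}). On the plane and on admissible tori with $L_j\ge1$, all covariances whose Fourier transforms are supported in $|k|\le2$ and bounded by $4/|d_\omega|$ have a common Gram constant $\gb$ (cf.\ the appendix). From now on $\|\cdot\|=\|\cdot\|_{16\gb}$ and $|\cdot|=|\cdot|_{16\gb}$.

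Let $\cB_j$ be the Banach space of interactions without constant term whose kernels have Fourier support in $|k|\le4$ in each variable, and which are invariant under $(x_1,\omega)\to(-x_1,-\omega)$ and under
\[
\psi_\omega^\pm(x)\to e^{\mp i\omega k_Fx'_1}\psi^\pm_\omega(x+a_jx'),\qquad x'\in\Z^2 .
\]
We call an element \emph{real} if complex conjugation of its kernels amounts to $\omega\to-\omega$. For small $a_0$, the last invariance and the support condition force the quadratic kernel to be diagonal in $\omega$ and invariant under all translations. The quartic kernel with four different labels is translation invariant for the same reason. Let
\begin{gather*}
O_\nu=\sum_\omega\la\psi^+_\omega,\psi^-_\omega\ra,\qquad O_z=\sum_\omega\la\psi^+_\omega,d_\omega\psi^-_\omega\ra,\\
O_1=\frac1\pi\sum_\omega\la\psi^+_\omega,\omega k_1\psi^-_\omega\ra,\qquad O_2=\int\psi^+_+\psi^-_+\psi^+_-\psi^-_-\,dx,
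\end{gather*}
all smoothed, and write $y\cdot O=y_1O_1+y_2O_2$. Taylor expansion at zero momentum, to first order for the quadratic kernel and to order zero for that quartic kernel, defines a bounded projection
\[
\Pi V=\nu(V)\,O_\nu+z(V)\,O_z+y(V)\cdot O .
\]
The coefficients are real if $V$ is real.

Given $V$, let $z=z(V)$ and absorb $zO_z$ into the Gaussian measure. This produces the factor $\prod_{k,\omega}(1-z\chi(k))$ and the covariance
\[
\frac{\chi(k)}{(1-z\chi(k))\,d_\omega(k)}=\Gamma_z(k)+\frac{\chi(\gamma k)}{(1-z)\,d_\omega(k)} .
\]
The function $\Gamma_z$ defined by this equation is smooth and supported in $1/\gamma\le|k|\le2$. Let $\cI_{\Gamma_z}$ denote integration over the field with covariance $\Gamma_z$, as in the appendix. Let $S_z$ drop the constant term, substitute $((1-z)\gamma)^{-1/2}\psi(x/\gamma)$ for $\psi(x)$, and smooth. The new field again has covariance $\Gamma$. We define
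\[
\cR(V)=S_z\,\cI_{\Gamma_z}(V-zO_z),\qquad\hat\cR_z(\hat V)=S_z\,\cI_{\cP\Gamma_z}(\hat V-z\cP O_z).
\]
On a torus, $z$ is always taken from the infinite volume interaction. Write $F(\hat V)=({\rm area})^{-1}\log\int e^{\hat V}d\mu_\Gamma$. Then
\begin{equation}\label{step}
F(\hat V)=\hat e_z(\hat V)+\gamma^{-2}F\big(\hat\cR_z(\hat V)\big),
\end{equation}
where $\hat e_z$ collects the normalization factor and the dropped constant, per unit area. Its infinite volume version is denoted by $e(V)$.

\begin{Lemma}\label{onestep}
Let $\gamma\ge4$ be large enough. On a small ball, uniformly in $j$ and $a_0$, these maps are bounded and analytic, and $\cR$ maps $\cB_j$ to $\cB_{j+1}$ and preserves reality. Moreover:
\begin{itemize}
\item[(i)] The derivative $A$ of $\cR$ at $0$ satisfies $AO_\nu=\gamma O_\nu$, $AO_z=0$ and $A(y\cdot O)=y\cdot O$. For a suitable $c>0$, the seminorm $[V]=\|(1-\Pi)V\|+c|z(V)|$ satisfies $[AV]\le\frac12[V]$.
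\item[(ii)] $\hat\cR_z$ has Lipschitz constant at most $\gamma^2$.
\item[(iii)] $|\hat\cR_z(\cP V)-\cP\cR(V)|+|\hat e_z(\cP V)-e(V)|\le CL_j^{-3}\|V\|$.
\end{itemize}
\end{Lemma}
\begin{Proof}
In the next two paragraphs $C$ is independent of $\gamma$. By Lemma~\ref{tree}, the linear part of $\cI_{\Gamma_z}$ has norm at most $1$ from $\|\cdot\|$ to $\|\cdot\|_\gb$, and the series converges on a ball whose radius depends on $\gamma$. On kernels with $r$ fields, $S_z$ has norm at most $C^r\gamma^{2-r/2}$ from $\|\cdot\|_\gb$ to $\|\cdot\|$. This is at most $C\gamma$ for all $r$, and at most $C/\gamma$ for $r\ge6$. The same holds on tori. This proves analyticity and (ii). The symmetries are preserved by construction.

For $r=2,4$ the kernel of $S_0V$ is an integral of $V_r$ against $\prod_i\phi(x'_i-x_i/\gamma)$, where $\phi$ is a Schwartz function. Expand this product about $x_i=x_1$, to first order if $r=2$ and to order zero if $r=4$. If $\Delta$ is the diameter of the points $x_i$, then
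\[
\min(1,\Delta/\gamma)^l\,(1+\Delta/\gamma)^3\le8\gamma^{-l}(1+\Delta)^3\qquad(l=1,2),
\]
so both remainders have norm at most $C\gamma^{-1}\|V\|_\gb$. The quartic main term vanishes by antisymmetry unless its four labels differ. Thus all main terms lie in the range of $\Pi$, and $\|(1-\Pi)A\|\le C/\gamma\le\frac14$.

The action of $A$ on the range of $\Pi$ follows from scaling. The self-contractions of $O_2$ vanish because $\Gamma_0$ is odd. So $[AV]=[A(1-\Pi)V]\le(\frac14+Cc)\|(1-\Pi)V\|$, which gives (i). Part (iii) follows from Lemma~\ref{tree}, and from Poisson summation for $\log(1-z\chi)$.
\end{Proof}

We fix $\gamma$. By Cauchy's estimate, $\cR-A$ has Lipschitz constant $C\ep$ on the ball of radius $\ep$.

\subsection{Iteration from a lattice model.}

For a model on $\LL_q$ let $\Omega=(LM)^{-1}\log\big(Z_q(\hat U)/Z_q(0)\big)$. All logarithms are those given by the convergent series.

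\begin{Lemma}\label{start}
Let $t$, then $a_0$, and then $\eta$ be small enough. An $\eta$-small model determines $V_0\in\cB_0$ and a number $e_{-1}$, and on admissible tori with $L_0\ge1$ it determines $\hat V_0$ and $\hat e_{-1}$, such that $\Omega=\hat e_{-1}+a_0^2F(\hat V_0)$ and
\[
\|V_0\|+|e_{-1}|+L_0^3|\hat V_0-\cP V_0|+a_0^{-2}L_0^3|\hat e_{-1}-e_{-1}|\le\ein:=Ca_0+C(a_0)\eta .
\]
These quantities depend analytically on the model, and $V_0$ is real if $U$ has real kernels.
\end{Lemma}
\begin{Proof}
Write $D_q((0,\omega k_F)+a_0k)=a_0(d_\omega(k)-P_\omega(k))$. Then $P_\omega/a_0$ is smooth uniformly in $a_0$ and vanishes to second order at $0$. Near each of the two zeros of $D_q$, subtract $a_0^{-1}\chi/(d_\omega-\chi P_\omega)$ from $1/D_q$. The remainder is smooth, bounded by $C/|D_q|$ with $C$ independent of $t$, and zero within distance $a_0$ of the zeros. Since $|D_q|\ge c(|k_0|+t\,||k_1|-k_F|)$, it has a Gram constant $C\sqrt{\log(1/t)}\le\lambda_*/16$ if $t$ and then $a_0$ are small.

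Integrate out the field with this covariance by Lemma~\ref{tree}. In the result substitute
\[
\psi_x^\pm=(a_0/q)^{1/2}\sum_\omega e^{\mp i\omega k_Fx_1}\psi^\pm_\omega(a_0x)
\]
and smooth. Each field gains a factor $C\sqrt{a_0}$, so we get an interaction of norm $C(a_0)\eta$, with the stated finite volume error.

The fields $\psi_\omega$ have covariance $\chi/(d_\omega-\chi P_\omega)$. We change it to $\Gamma$ by adding $\sum_\omega\la\psi_\omega^+,P_\omega\psi_\omega^-\ra$, smoothed, to the interaction, and dividing by $\prod_{k,\omega}(1-\chi P_\omega/d_\omega)$. The added term has norm $O(a_0)$. The $l$-th derivatives of $\log(1-\chi P_\omega/d_\omega)$ are $O(a_0|k|^{1-l})$, so its Fourier transform is $O(a_0|x|^{-3})$. By Poisson summation, its Riemann sum differs from its integral by $O(a_0L_0^{-3})$.
\end{Proof}

Let $V_{j+1}=\cR(V_j)$ and $e_j=e(V_j)$, and let $\hat V_j,\hat e_j$ be the finite volume versions. Put $\ep_{-1}=\ein$ and $\ep_j=\|V_j\|+\frac12\ep_{j-1}$. As long as these numbers are small, Lemma~\ref{onestep} gives
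\[
L_{j+1}^3|\hat V_{j+1}-\cP V_{j+1}|\le\gamma^{-1}L_j^3|\hat V_j-\cP V_j|+C\|V_j\|,
\]
and hence
\begin{equation}\label{fv}
|\hat V_j-\cP V_j|+|\hat e_j-e_j|\le CL_j^{-3}\ep_j .
\end{equation}
We stop at a scale $J$ with $L_*\le L_J\le\gamma L_*$, where $L_*$ is a large constant. Constants which depend on $L_*$ will be written $C_*$. Neither $C$ nor $C_*$ depends on $a_0$. By Lemma~\ref{tree}, the series for $F$ at this scale converges on a ball of radius $1/C_*$, and its linear part has norm at most $1$. So there is an $\ep_*>0$, depending on $L_*$, such that if $\ep_j\le\ep_*$ for $j\le J$, then by (\ref{step})
\begin{equation}\label{Om}
\Omega=\hat e_{-1}+\sum_{0\le j<J}a_j^2\hat e_j+a_J^2F(\hat V_J).
\end{equation}

\noindent{\bf Remark:} If $U$ is quadratic, so is every $V_j$. The covariances which we integrate out vanish near the zeros of $D_q$, so there the kernel changes only through the subtraction of $zO_z$ and the rescaling. For $U=(e^{\mu-\mu_0}-1)\la\psi^+,(1-D_q)\psi^-\ra$ we have $z(V_0)=1-e^{\mu-\mu_0}$, and this gives
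\begin{equation}\label{quad}
\Pi V_j=a_j^{-1}(1-e^{\mu_0-\mu})\,O_\nu,\qquad[V_{j+1}]\le\tfrac34[V_j]+C|\nu(V_j)|^2\qquad(j\ge1)
\end{equation}
as long as $V_j$ is small. In particular $V_j\to0$ if $U=0$.

\section{The XXZ chain}\label{XXZ}

\subsection{Bethe levels.}

On the ring $\frac12\Z/L\Z$, with the spatial boundary condition (\ref{bc}), consider fermions with
\[
H'=-t'\sum_x\big(c^*_{x+1/2}c_x+c_x^*c_{x+1/2}+2\Delta\,n_xn_{x+1/2}\big)-\mu'\sum_xn_x,\qquad n_x=c_x^*c_x .
\]
We use the finer lattice because its filling $\rho/2$ stays away from $\frac12$. We need only the coordinate Bethe ansatz \cite{YY}, with a twist. Take $n$ distinct numbers $I_j\in\Z+\frac{n+1}2$. If
\begin{equation}\label{bethe}
Lk_j=2\pi I_j+p_1-\sum_l\Theta(k_j,k_l),\qquad
\Theta(k,k')=2\arctan\frac{\Delta\sin\frac{k-k'}4}{\cos\frac{k+k'}4-\Delta\cos\frac{k-k'}4},
\end{equation}
then the Bethe vector solves the eigenvalue equation with energy $\sum_j(-2t'\cos(k_j/2)-\mu')$. At $\Delta=0$ it is a Slater determinant.

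The \emph{Fermi sea} is the set $|I_j|\le(n-1)/2$. Its particle-hole excitations at the two ends are labelled by two partitions, of integers $\cN_+$ and $\cN_-$. There are $d_\cN$ of them with $\cN_++\cN_-=\cN$. Shifting all $I_j$ by $k$ amounts to replacing $p_1$ by $p_1+2\pi k$. Formulae like the following are well known (cf.~\cite{Ko}). We give a proof because we need complex parameters.

\begin{Lemma}\label{BA}
On a complex neighbourhood of $(t',\Delta)=(t_2,0)$ there are analytic functions $\mu',f,v',f_0,f_1$, real for real arguments, with the following property. For bounded $\xi,p_1$, fixed partitions and large $L$, the corresponding free level continues analytically to an eigenvalue of $H'$ on the whole neighbourhood. It equals
\begin{equation}\label{levels}
Lf+\frac1L\Big(\pi v'(A_1+2\cN)+f_1A_2+f_0(\alpha_+^2+\alpha_-^2)\Big)+O(L^{-2}).
\end{equation}
Finitely many different sets $\{I_j\}$ give eigenvalues with at least the corresponding multiplicities. Moreover $v'(t_2,0)=v_0$, $f_0=O(\Delta^2)$ and $f_1=-4t'\Delta\sin^2(k_F/2)+O(\Delta^2)$.
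\end{Lemma}
\begin{Proof}
Let $\cal A$ be the space of bounded analytic functions on a small complex neighbourhood of $[-k_F,k_F]$. As $k_F<\pi$, the function $\Theta$ is analytic and $O(\Delta)$ on a slightly larger one. For $\n\in{\cal A}^*$ of norm at most $2$, the equation
\[
k(x)=x-\n\big[\Theta(k(x),k(\cdot))\big]
\]
is solved in $\cal A$ by contraction. Thus ${\cal F}(\n)=\n[-2t'\cos(k/2)-\mu']$ is bounded and analytic in $\n$ and in the parameters.

Take $\n=L^{-1}\sum_j\delta_{x_j}$ with $x_j=(2\pi I_j+p_1)/L$. Then $k_j=k(x_j)$ solves (\ref{bethe}), with energy $L{\cal F}(\n)$. Different Bethe vectors are linearly independent for $\Delta$ near $0$. So the polynomial whose roots are their energies divides the characteristic polynomial there, and by analyticity it does so everywhere.

Let $\n_0=dx/2\pi$ on $[-k_F,k_F]$. The Euler--Maclaurin formula gives, for $\phi$ in the unit ball of $\cal A$,
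\[
(\n-\n_0)[\phi]=\sum_\omega\Big(\frac{\alpha_\omega}L\phi(\omega k_F)+\frac{2\pi}{L^2}\Big(\frac{\alpha_\omega^2}2-\frac1{24}+\cN_\omega\Big)\omega\phi'(\omega k_F)\Big)+O(L^{-3}).
\]
The function $\tilde\varepsilon(x)=d{\cal F}(\n_0)\delta_x$ is even, and $\mu'$ enters it additively. Choose $\mu'$ so that $\tilde\varepsilon(k_F)=0$, and put $v'=\tilde\varepsilon'(k_F)$. Taylor's formula for $\cal F$ to second order, and the symmetry $x\to-x$, give (\ref{levels}).

To first order in $\Delta$, the energy shift is the expectation of the interaction in the Slater determinant. This is $-t'\Delta L^{-1}\sum_{j,l}(1-\cos\frac{x_j-x_l}2)$, from which the statements on $f_0$ and $f_1$ follow.
\end{Proof}

We always take this value of $\mu'$. Since $v'(t',0)=v_0t'/t_2$, we may use
\[
u=\big(-\pi(v'-v_0),\,-f_1\big)
\]
as local coordinates in place of $(t',\Delta)$.

Expand $e^{-H'}$ in a Dyson series in the bond terms. Its coherent state kernel factorizes over connected sets of bonds. For small $t$, the cluster expansion gives its logarithm, as at the end of Sect.~\ref{red}. We obtain a model $U(u)$ on $\LL_2$ with
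\begin{equation}\label{tr}
Z_2(\hat U(u))=\Tr\big(e^{i\vartheta_1\sum n_x}e^{-MH'}\big).
\end{equation}
It is analytic in $u$ and vanishes at $u=0$, so it is $C|u|$-small. We now fix $t$, and write $V_j(u)$ for the trajectory of this model.

\subsection{The trajectories of the XXZ chain.}

\begin{Lemma}\label{test}
Let $L'$ be large. Suppose that
\[
\big|c_0+c_1\xi/L+(c_2A_1+c_3A_2)/L^2\big|\le\ep/L'^2
\]
for all admissible $(L,n,p_1)$ with $L'\le L\le4L'$. Then $L'|c_1|+|c_2|+|c_3|\le C\ep$.
\end{Lemma}
\begin{Proof}
Modulo $1$, the number $\rho L$ moves in steps of length between $\rho_0$ and $\frac12$. So we can find $L=L'+O(1)$ and $n$ with $\xi\in[\frac14,\frac34]$. Comparing $p_1=0$ with $p_1=\pi/8$ gives $c_3=2c_2+O(\ep)$. For $p_1=0$ the expression is therefore $c_0+c_1\xi/L+c_2(\xi^2-\frac16)/L^2$, up to $O(\ep/L^2)$. Both $\xi$ and $\xi-1$ are admissible. Averaging them with weights $1-\xi$ and $\xi$ gives
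\[
c_0+c_2\big(\xi(1-\xi)-\tfrac16\big)/L^2=O(\ep/L^2),\qquad\xi(1-\xi)-\tfrac16\in[\tfrac1{48},\tfrac1{12}].
\]
Repeat this with $L=3L'+O(1)$ and subtract. As $\frac1{48}>\frac1{108}$, we get $c_2=O(\ep)$. Comparing $\xi$ with $\xi-1$ then bounds $c_1$.
\end{Proof}

\begin{Proposition}\label{ref}
Given $\theta>0$, one can choose $L_*$, then $\ep_*$, then $a_0$, and then an arbitrarily small $r>0$, such that $\ep_j\le\ep_*$ for all $j$ and all complex $|u|<2r$, and
\[
\sup_{|u|<2r}\|V_j(u)-u\cdot O\|\le\theta r\qquad\hbox{for all large }j.
\]
\end{Proposition}
\begin{Proof}
Assume that $\ep_i\le\ep_*$ for $i\le j$ and $|u|<2r$. Take an admissible torus with $L_*\le L_j\le4L_*$ and $\vartheta_1=0$, and let $M\to\infty$. We compute $\Omega$ in two ways.

By (\ref{Om}), $\Omega$ is analytic in $u$ and bounded uniformly in $M$. It vanishes at $u=0$, where all logarithms are principal values mode by mode. For real $u$ close enough to $0$, depending on $L$, the Fermi sea continues to the unique ground state of $H'$. By (\ref{tr}), Vitali's theorem and (\ref{levels}), for all $|u|<2r$,
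\begin{equation}\label{exact}
\lim_M\Omega=f(0)-f(u)+L^{-2}\big(u_1A_1+u_2A_2+O(|u|^2+L^{-1})\big).
\end{equation}

On the other hand, $\int\chi\,d_\omega^{-1}\,dk_0/2\pi$ is an odd function of $k_1$ with compact support, equal to $\frac12{\rm sgn}(\omega k_1)$ plus a smooth function. By the Euler--Maclaurin formula, the expectations per unit area of $O_\nu$, $O_1$, $O_2$ are therefore
\[
\xi/L_j,\qquad{\rm const}+A_1/L_j^2,\qquad A_2/L_j^2,
\]
up to $O(L_j^{-3})$. Insert these into the linear part of $F$ in (\ref{Om}). By (\ref{fv}) and $\ep_i\le2^{j-i}\ep_j$, the finite volume errors add up to at most $C\sum_{i\le j}a_i^2L_i^{-3}\ep_i\le CL^{-2}L_*^{-1}\ep_j$. With $\nu=\nu(V_j)$ and $y=y(V_j)$ we get
\[
\lim_M\Omega=c_0+\frac{a_j\nu\xi}L+\frac1{L^2}\Big(y_1A_1+y_2A_2+O\big(L_*^{-1}\ep_j+C_*[V_j]+C_*\ep_j^2\big)\Big),
\]
where $c_0$ does not depend on the torus.

By Lemma~\ref{onestep}, $[V_{i+1}]\le\frac12[V_i]+C\|V_i\|^2$, so $[V_j]\le C2^{-j}\ein+C\ep_*\ep_j$. Also $L^{-1}\le a_j\le C2^{-j}\ein$. Applying Lemma~\ref{test} to the difference of the two formulae, we obtain
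\begin{equation}\label{boot}
\|V_j-u\cdot O\|\le\theta'\ep_j+C_*2^{-j}\ein+C|u|^2,\qquad\theta'=CL_*^{-1}+C_*\ep_* .
\end{equation}
We can make $\theta'$ as small as we wish by choosing $L_*$ and then $\ep_*$. If $\theta'\le\frac13$, then (\ref{boot}) gives $\ep_j\le\frac34\ep_{j-1}+C|u|+C_*2^{-j}\ein$. The same holds at the earlier scales, so
\[
\ep_j\le C|u|+C_*(3/4)^j\ein .
\]
For small $a_0$ and $r$ this implies $\ep_{j+1}\le C\ep_j\le\ep_*$, which closes the induction. Inserting the last bound into (\ref{boot}) proves the second claim.
\end{Proof}

\subsection{Completeness at low energy.}

For a trajectory with $\ep_j\le\ep_*$ for all $j$, put $e_\infty=e_{-1}+\sum_{j\ge0}a_j^2e_j$. By (\ref{fv}) and (\ref{Om}),
\begin{equation}\label{bulk}
\Omega=e_\infty+O(L^{-2})
\end{equation}
on all admissible tori. For the XXZ chain, (\ref{exact}) shows that $e_\infty=f(0)-f(u)$.

The free factors are $Z_q(0)=\prod_{k_1}(1+e^{i\vartheta_1-M\varepsilon_q(k_1)})$. Let $f^{(q)}=\int_{-k_F}^{k_F}\varepsilon_q\,dk/2\pi$, so that $f^{(2)}=f(0)$. Take out the contribution of the Fermi sea, and linearize $\varepsilon_q$ in the remaining convergent product. For $L\le M\le4L$ this gives
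\begin{equation}\label{free}
e^{LMf^{(1)}}Z_1(0)-e^{LMf^{(2)}}Z_2(0)\to0,\qquad\hbox{and both terms are bounded},
\end{equation}
uniformly on admissible tori, because the slopes agree.

From now on $n=\rho L$, and $L\to\infty$ along a sequence on which $p_1$ converges. By (\ref{levels}), for each $k\in\Z$ and each pair of partitions, an eigenvalue of $L(H'-Lf)$ in the $n$-particle sector converges to
\begin{equation}\label{lim}
\frac{2\pi v'+2f_0-f_1}{4\pi^2}\,(p_1+2\pi k)^2+2\pi v'\Big(\cN-\frac1{12}\Big),
\end{equation}
with $p_1$ replaced by its limit. Let $Z_{\rm str}(u,\beta)$ be the sum of $e^{-\beta\varpi}$ over these numbers $\varpi$. It is analytic in $|u|<2r$. We show that there are no other levels.

\begin{Lemma}\label{compl}
For real $|u|<2r$, rational $\beta\in(1,4)$ and $M=\lfloor\beta L\rfloor$, the $n$-particle trace $\Tr_n\,e^{-M(H'-Lf)}$ converges to $Z_{\rm str}(u,\beta)$.
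\end{Lemma}
\begin{Proof}
The trace is a Fourier coefficient in $\vartheta_1$ of $e^{LMf}Z_2(\hat U(u))$. By (\ref{bulk}) and (\ref{free}) it is bounded for complex $|u|<2r$ and $1\le\beta\le4$. By Montel's theorem it suffices to consider a subsequence along which it converges for all $u$ and all rational $\beta$. Let $R(u,\beta)$ be the limit minus $Z_{\rm str}(u,\beta)$. This is analytic in $u$. It vanishes at $u=0$, where the Slater determinants form a basis and the sum over them converges dominatedly.

For real $u$, the bounds at $\beta=1$ and $\beta=4$ show that on $(1,4)$ the limit is the Laplace transform of a vague limit of the counting measures of $L(H'-Lf)$. By Lemma~\ref{BA}, $R(u,\cdot)$ is thus the Laplace transform of a nonnegative integer valued measure. In particular it is log-convex, and $R(u,3)\le R(u,\frac32)^2$.

Suppose that this measure is nonzero for some $u$. Then for each rational $\beta$ the function $x\mapsto R(xu,\beta)$ vanishes at $0$ to a finite order $k(\beta)\ge1$. By log-convexity, $k$ is concave on the rationals in $(1,4)$. As it is integer valued, it is constant. But the inequality above gives $k(3)\ge2k(\frac32)$, a contradiction.
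\end{Proof}

\section{Solving the flux sector}\label{solve}

\subsection{Matching the flux tube with an XXZ chain.}

Let $V'_j$ be the trajectory of the model $U(g,\mu)$ of Proposition~\ref{grass}.

\begin{Proposition}\label{shadow}
Let $\theta$ and $r$ in Proposition~\ref{ref} be small enough. There is a $g_0$ such that for $g\ge g_0$ one can find real $\mu$ and $u$, with $|u|<r$, for which $V'_j$ satisfies $\ep_j\le\ep_*$ for all $j$, and $\|V'_j-V_j(u)\|\to0$.
\end{Proposition}
\begin{Proof}
For large $j$, the map $u\mapsto V_j(u)-u\cdot O$ has Lipschitz constant $C\theta$ on $|u|\le r$, by Cauchy's estimate. Also $y(V_j(0))=0$ by (\ref{quad}). So as long as $|y(V'_j)|\le r/2$, we can write uniquely
\[
V'_j=V_j(u_j)+X_j,\qquad y(X_j)=0,
\]
with $u_j$ real and continuous in $V'_j$. Note that $\|X_j\|\le C([X_j]+|\nu(X_j)|)$. If $\|X_j\|\le r$, then
\[
V'_{j+1}=V_{j+1}(u_j)+AX_j+O(r\|X_j\|).
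\]
Hence $|u_{j+1}-u_j|\le C\|X_j\|$, and by Lemma~\ref{onestep}(i),
\begin{align*}
[X_{j+1}]&\le\tfrac12[X_j]+C(\theta+r)\|X_j\|,\\
|\nu(X_{j+1})-\gamma\nu(X_j)|&\le C_1[X_j]+C(\theta+r)\|X_j\|.
\end{align*}
These constants do not depend on $\theta$, $L_*$, $a_0$ or $r$.

Put $B=C_1+1$ and $\eta_j=\eta\,(3/4)^{j-j_1}$, with $\eta\ll r$ and $j_1$ large. Consider the condition
\[
[X_j]\le\eta_j,\qquad|\nu(X_j)|\le B\eta_j.\tag{$*_j$}
\]
For small $\theta$ and $r$, it implies $[X_{j+1}]\le\eta_{j+1}$. If moreover $\nu(X_j)=\pm B\eta_j$, then $\pm\nu(X_{j+1})>B\eta_{j+1}$.

Suppose we have a closed interval of values of $\mu$ on which $(*_i)$ holds for $j_1\le i\le j$, and on which $\nu(X_j)$ takes both extreme values. By continuity it has a closed subinterval with the same property for $j+1$. Take $\mu$ in the intersection of these intervals. Then $X_j\to0$, and $u_j$ converges, moving by at most $C\eta$ in total. The limit $u$ has the required property, provided that $|u_{j_1}|\le r/8$.

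It remains to find the first interval. For $g=\infty$ the model is quadratic, by Proposition~\ref{grass}(i), and (\ref{quad}) applies. Let $\mu$ range over the interval where $|a_{j_1}^{-1}(1-e^{\mu_0-\mu})|\le2B\eta$. Then $u_{j_1}=0$, $\nu(X_{j_1})$ covers $[-2B\eta,2B\eta]$, and
\[
[X_{j_1}]\le C\eta^2+C(3/4)^{j_1}\le\eta/2
\]
if $\eta$ is small and then $j_1$ is large. Up to that scale $\ep_j\le C(\ein+\eta)$. With $j_1$ fixed, $V'_0,\ldots,V'_{j_1}$ converge to their values at $g=\infty$, uniformly in $\mu$ and $\rho$. So the first interval exists for all $g\ge g_0$.
\end{Proof}

\begin{Proposition}\label{univ}
For these $\mu$ and $u$, let $\Omega',e'_\infty$ refer to the flux tube and $\Omega,e_\infty$ to the XXZ chain. Then, uniformly on the tori of Proposition~\ref{grass},
\[
(\Omega'-e'_\infty)-(\Omega-e_\infty)=o(L^{-2}).
\]
\end{Proposition}
\begin{Proof}
Fix $l$ and let $i=J-l$, so that $i\to\infty$ with $L$. By (\ref{fv}) and Lemma~\ref{start}, the terms with $j<i$ in (\ref{Om}) differ from their infinite volume values by $O(L^{-2}\gamma^{-l})$ in total, for each model. By Proposition~\ref{shadow}, the terms with $j\ge i$ in $e'_\infty-e_\infty$ add up to $o(a_i^2)=o(L^{-2})$.

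Also $|\hat V'_i-\hat V_i|\le CL_i^{-3}+o(1)$. Each further step multiplies this difference by at most $\gamma^2$, and adds $o(1)$ because $z(V'_j)-z(V_j)\to0$. So each of the remaining $l+1$ terms of (\ref{Om}) differs between the two models by at most $C_*a_i^2(L_i^{-3}+o(1))$. After multiplication by $L^2$, the upper limit of the whole difference is at most $C_*(l+1)\gamma^{-l}$. Now let $l\to\infty$.
\end{Proof}

\subsection{The energy levels.}

\begin{Proof}[Proof of Theorem~\ref{main}]
Take $\mu$ and $u$ from Proposition~\ref{shadow}, and put $f'=f^{(1)}-e'_\infty$. Then $|f'|\le1$, since $t$ and $\ep_*$ are small. By (\ref{bulk}), (\ref{free}) and Proposition~\ref{univ},
\[
e^{LMf'}Z_1(\hat U)-e^{LMf(u)}Z_2(\hat U(u))\to0
\]
uniformly in $\vartheta$ and $L\le M\le4L$, and both terms are bounded. Multiply by $e^{-in\vartheta_1}$ and average over $\vartheta$. As $K>2L$, this selects the $n$-particle sector in (\ref{tr}). Define
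\[
\sigma=\frac{\tau c_F+\mu\rho+f'}{tg^2},\qquad v=\frac{v'(u)}{tg^2},\qquad\frac1{2\mathsf m}=\frac{2\pi v'(u)+2f_0(u)-f_1(u)}{4\pi^2\,tg^2}.
\]
These are positive, because $\tau$ is large and $u$ is small. Proposition~\ref{grass}(ii) now gives
\[
\sum_ie^{-Mtg^2(E_i-\sigma L)}-\Tr_n\,e^{-M(H'-Lf)}\to0 .
\]

By compactness it suffices to prove the theorem along sequences of $(L,K,\bp)$ on which $p_1$ converges. Along such a sequence, the Laplace transforms of the counting measures of the numbers $tg^2L(E_i-\sigma L)$ are bounded on $[1,4]$. By Lemma~\ref{compl} they converge on $(1,4)$ to $Z_{\rm str}(u,\cdot)$. The measures are integer valued, so their supports are bounded below uniformly. By uniqueness of Laplace transforms, they converge vaguely to the counting measure of (\ref{lim}). Hence for each $i$ their $i$-th point converges to the $i$-th point of (\ref{lim}), which is $tg^2\varpi_i(\lim p_1)$. As $\varpi_i$ is continuous, the theorem follows.
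\end{Proof}

\section{Conclusion.}

At strong coupling, the low energy spectrum of an off-axis colour flux tube in $SU(N)$ lattice gauge theory is that of a free string. The gauge group, the coupling and the direction enter only through the three constants $\sigma$, $v$ and $\mathsf m$.

Three problems remain. For a tube ending on static quarks, where the expected term is $-\pi v/(24L)$, the renormalization map has to be extended to a world sheet with boundary. For a direction outside the coordinate planes one expects $c=2$, but the limit $g\to\infty$ is then no longer the free fermion chain used here. Finally, our expansion does not reach the couplings at which tubes along the axes become rough.

\appendix
\section{Gaussian integration of fermions.}

Let $\Gamma$ be a translation invariant covariance, on a lattice or in the continuum. A number $\gb\ge1$ is a \emph{Gram constant} for $\Gamma$ if $\gb^2$ bounds the normalized integral of the absolute value of its Fourier transform. On a torus the integral is the corresponding Riemann sum. Put
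\[
\cI_\Gamma(V)(\psi)=\log\int e^{V(\psi+\phi)}d\mu_\Gamma(\phi).
\]
Its term $\cI^{(k)}_\Gamma(V)$ of order $k$ is $1/k!$ times the truncated expectation of $k$ copies of $V$.

We use the standard tree formula (cf.~\cite{GeMa,GMR}). The truncated expectation of $k$ even monomials is
\[
\sum_T\pm\prod_{l\in T}\Gamma_l\int dP_T({\bf u})\,\det\big({\bf u}_{i(a)}\cdot{\bf u}_{i(b)}\;\Gamma_{ab}\big).
\]
Here $T$ runs over the sets of $k-1$ contractions which connect the monomials. The measure $P_T$ is a probability measure on $k$-tuples of unit vectors, independent of $\Gamma$. The indices $a,b$ run over the remaining fields $\phi^-$ and $\phi^+$, and $i(a)$ is the monomial containing $a$. In infinite volume this formula defines $\cI_\Gamma$. There we consider interactions which are invariant, up to phases of the fields, under a lattice of translations, and the constant term means its average per unit area.

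\begin{Lemma}\label{tree}
Let $\alpha=\int|\Gamma(x)|(1+|x|)^3dx$. Then
\[
\|\cI_\Gamma^{(k)}(V)\|_\gb\le\alpha^{k-1}\|V\|^k_{16\gb},
\]
and the same holds on a torus without the weights. If $\Gamma$ decays rapidly, $\gb$ is also a Gram constant for its periodization $\cP\Gamma$, and $\alpha\|V\|_{16\gb}\le\frac12$, then on a torus with shorter side $L\ge1$
\[
|\cI_{\cP\Gamma}(\cP V)-\cP\cI_\Gamma(V)|_\gb\le C_\Gamma L^{-3}\|V\|_{16\gb}.
\]
\end{Lemma}
\begin{Proof}
Let the $k$ monomials have $r$ fields in total. There are at most $2^r$ choices of external fields and at most $k!\,4^r$ trees. By Gram's inequality the determinant is bounded by a factor $\gb$ per field. The weight $(1+{\rm diam})^3$ of all the points is at most the product of the weights of the kernels and of the tree lines. Integrating along the tree proves the first bound, with a factor $2^{-r}$ to spare.

Since a tree has no loops, each term of $\cI_{\cP\Gamma}(\cP V)$ unfolds to the plane. It is the periodization of the corresponding term of $\cI_\Gamma(V)$, with $\cP\Gamma$ in place of $\Gamma$ in the determinant only. If the points have diameter at least $L/2$, the weight supplies the factor $CL^{-3}$ for both determinants. Otherwise their entries differ by at most $C_\Gamma L^{-3}$. Convex combinations of $\Gamma$ and $\cP\Gamma$ still obey Gram's bound with constant $\gb$. So by linear interpolation the determinants differ by at most $C_\Gamma L^{-3}r^2$ times that bound. The spare factor absorbs $r^2$.
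\end{Proof}

\end{document}
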